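\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mS}{\mathbb S}
\newcommand{\mH}{\mathbb H}
\newcommand{\tM}{\widetilde M}
\newcommand{\ep}{\varepsilon}
\newcommand{\lamin}{\lambda_{\min}}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Rigidity of the mass endomorphism]{Rigidity of the mass endomorphism and the spinorial Yamabe problem on conformally flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed conformally flat spin manifold of dimension $n\ge3$ with invertible Dirac operator. Ammann, Humbert and Morel proved that the conformal infimum of the first normalized Dirac eigenvalue is strictly smaller than on the sphere, provided the mass endomorphism does not vanish. We show that the mass endomorphism can vanish identically only if $M$ has the same universal cover as $\mS^n\setminus\Lambda$, where $\Lambda$ is a closed subset of a round circle. This list of universal covers is optimal. Nothing is assumed about the Yamabe invariant, the holonomy or the developing map. The strict inequality and the existence of a minimizer follow for all other $M$.
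\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g,\sigma)$ be a closed connected spin manifold of dimension $n\ge3$. For $\tilde g\in[g]$, denote by $\lambda_1^+(\tilde g)$ and $\lambda_1^-(\tilde g)$ the positive and the negative eigenvalue of the Dirac operator $D$ closest to zero, and put
$$\lamin^\pm(M,[g],\sigma)=\inf_{\tilde g\in[g]}|\lambda_1^\pm(\tilde g)|\,\Vol(M,\tilde g)^{1/n}.$$
These numbers are positive and at most $\frac n2\omega_n^{1/n}$, where $\omega_n=\Vol(\mS^n)$ \cite{A1,AGHM}. Ammann \cite{A2} showed that the strict inequality
\begin{equation}\label{strict}
\lamin^\pm(M,[g],\sigma)<\frac n2\,\omega_n^{1/n}
\end{equation}
solves the spinorial Yamabe problem for the corresponding sign. That is, there is a spinor with
$$D\varphi=\pm\lamin^\pm|\varphi|^{2/(n-1)}\varphi,\qquad\|\varphi\|_{2n/(n-1)}=1,$$
and the generalized metric $|\varphi|^{4/(n-1)}g$ attains the infimum.

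Suppose that $g$ is (locally) conformally flat and $\ker D=0$. The constant term of the Green function of $D$ at the diagonal is a self-adjoint field $\alpha$, the \emph{mass endomorphism}. Its relevance comes from the following result.

\begin{thm}[Ammann, Humbert, Morel \cite{AHM}]\label{old}
Let $M$ be conformally flat with $\ker D=0$ and $\alpha\not\equiv0$. Then \eqref{strict} holds for at least one sign. It holds for both signs if $n\not\equiv3\bmod4$.
\end{thm}

The hypothesis on $\alpha$ is hard to check. It is verified in \cite{AHM} for $\R P^{4k+3}$. Hermann \cite{H} and Ammann, Dahl, Hermann and Humbert \cite{ADHH} proved that $\alpha\ne0$ for generic metrics that are flat near one point, but their perturbations do not preserve conformal flatness. The general question of strictness is listed as open in \cite{WZ,WX}, and \cite{WX} reports a gap in the treatment of non-conformally flat metrics in \cite{SX}.

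It is asked in \cite{AHM} whether $\alpha$ has a rigidity property like that in the positive mass theorem. The literal analogue fails, because $\alpha\equiv0$ on flat tori as well as on $\mS^n$. We prove a rigidity theorem in which the sphere is replaced by the following class.

\begin{defn}
A closed conformally flat manifold is \emph{circular} if its universal cover is conformally diffeomorphic to the universal cover of $\mS^n\setminus\Lambda$, for a closed, possibly empty, subset $\Lambda$ of a round circle.
\end{defn}

If $\Lambda$ has $0$, $1$ or $2$ points, one obtains the spherical space forms, the flat manifolds and the quotients of $\R\times\mS^{n-1}$. The other circular manifolds come from Fuchsian groups. Either $\Lambda$ is a Cantor set, or $M$ is modelled on $\mH^2\times\mS^{n-2}$.

\begin{thm}\label{main1}
Let $(M,g,\sigma)$ be a closed connected conformally flat spin manifold of dimension $n\ge3$ with $\ker D=0$. If the mass endomorphism vanishes on a nonempty open set, then $M$ is circular.

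Conversely, the universal cover of every circular manifold has a closed spin quotient with $\ker D=0$ and $\alpha\equiv0$.
\end{thm}

This removes the mass endomorphism from the hypotheses of Theorem~\ref{old}.

\begin{thm}\label{main2}
Let $(M,g,\sigma)$ be a closed connected conformally flat spin manifold of dimension $n\ge3$ with $\ker D=0$. If $M$ is not circular, then \eqref{strict} holds for at least one sign, and for both signs if $n\not\equiv3\bmod4$. The corresponding infima are attained by generalized metrics.
\end{thm}

The fundamental group of a circular manifold has a subgroup of finite index that is abelian, free, a surface group or, for $n=3$, a surface group times $\Z$. For any other fundamental group, Theorem~\ref{main2} applies to every flat conformal structure and every spin structure without harmonic spinors. The developing map need not be injective, and the holonomy need not be discrete. We do not determine which individual circular manifolds have $\alpha\equiv0$ or satisfy \eqref{strict}.

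The proof has an analytic and a dynamical part. In Section~2 we continue $\alpha$ to the complex domain, where deck transformations with a rotation part produce singularities. In Section~3 we control the cancellations among these singularities. It follows that, if $\alpha\equiv0$ and $M$ is not circular, a round ball cannot come back close to itself with a twist. In Section~4 we show that this is impossible on a closed manifold.

We borrow three classical ideas: the maximal balls of Kulkarni and Pinkall \cite{KP}, the continuation of harmonic functions to the Lie ball \cite{ACL}, and the periodicity argument of Morse and Hedlund \cite{MH}.

\section{The mass endomorphism}

From now on $M$ is conformally flat and $\ker D=0$. Let $\tM$ be the universal cover, $\Gamma$ the deck group, $\dev:\tM\to\mS^n=\R^n\cup\{\infty\}$ the developing map and $\rho$ its holonomy. To \emph{choose coordinates} means to compose $\dev$ with an orientation preserving M\"obius transformation. Circles and spheres are round and may pass through $\infty$. We pass to subsequences without comment.

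\subsection{Round balls in the universal cover}

The notions in this subsection go back to \cite{KP}. A \emph{ball} is an open set $B\subset\tM$ that $\dev$ maps diffeomorphically onto a round ball of $\mS^n$. We describe a ball and its points by their images, but two balls \emph{meet} only if they intersect in $\tM$.

A point $\xi\in\partial\dev B$ is \emph{ideal} if $(\dev|_B)^{-1}$ has no limit at $\xi$. The ideal points form a closed set $I(B)$. If $I(B)$ is empty, then $\overline B$ is contained in a larger ball. Each ball carries a hyperbolic metric, and a \emph{core geodesic} is a geodesic joining two ideal points.

The intersection of two round balls is connected. Hence $\dev$ is injective on the union of two balls that meet. This has the following consequences.
\begin{itemize}
\item[(B1)] If two balls meet, no ideal point of one lies in the image of the other. A common boundary point that lies in the closure of the intersection of the images is ideal for both or for neither.
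\item[(B2)] Two balls meeting a third one meet each other if the three images have a common point.
\item[(B3)] If $\gamma\ne1$ and $\gamma B$ meets $B$, then $\rho(\gamma)$ has no fixed point in $\dev B$.
\end{itemize}
We write $B_k\to B$ if $\dev B_k\to\dev B$ and $B_k$ meets $B$ for large $k$. Gluing the inverses of $\dev$, and using that $\Gamma$ acts properly, we obtain:
\begin{itemize}
\item[(B4)] If $\dev B_k$ tends to a round ball $E$, and points $x_k\in B_k$ converge to a point over $E$, then $B_k$ converges. Limits of ideal points are ideal. If $B_k$ and $\gamma_kB_k$ converge and $\rho(\gamma_k)$ is bounded, then $\gamma_k$ takes finitely many values.
\end{itemize}

A \emph{pencil} is a family of balls $(B_t)_{t\in J}$, with $J$ an interval, such that $B_s$ meets $B_t$ for $|s-t|<\pi$ and, in suitable coordinates,
$$\dev B_t=\{x_1\cos t+x_2\sin t>0\}.$$
Its \emph{axis} is the $(n-2)$-sphere $\{x_1=x_2=0\}\cup\{\infty\}$, and its \emph{length} is that of $J$. Every pencil extends to a unique maximal one with the same axis, for which $J$ is closed. A pencil is \emph{complete} if $J=\R$.

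\begin{lem}\label{complete}
If $\tM$ contains a complete pencil with axis $S$, then either $\tM$ is the universal cover $\mH^{n-1}\times\R$ of $\mS^n\setminus S$, or $\dev$ identifies $\tM$ with $\mS^n\setminus\Lambda$ for some $\Lambda\subsetneq S$.
\end{lem}

\begin{proof}
The union of the pencil covers $\mS^n\setminus S$. It is open and closed in the connected set $\tM\setminus\dev^{-1}S$, and so equals it. If $\dev^{-1}S=\emptyset$, we are in the first case. Otherwise a small loop around $S$ lifts to a loop, so the covering has one sheet. A local diffeomorphism that is injective on a dense open set is injective.
\end{proof}

In the next three lemmas we assume that there is no complete pencil. In particular, $\tM$ is neither $\mS^n$ nor $\R^n$. Let $\mH=\{x_n>0\}$ and $o=e_n$. A \emph{frame} is an orientation preserving conformal diffeomorphism $\phi$ from $\mH$ onto a ball. Frames converge if their balls and the M\"obius maps $\dev\phi$ do. On a ball, let $\kappa$ be the ratio of $g$-length to hyperbolic length.

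\begin{lem}\label{compact}
Let $\phi_k$ be frames and $c>0$. Suppose that $\phi_k(o)$ lies on a geodesic segment, ray or line, each end of which is an ideal point or a point where $\kappa\ge c$. Then a subsequence of $\phi_k$ converges modulo $\Gamma$.
\end{lem}

\begin{proof}
We may assume $\phi_k(o)\to x$. If $m_k=\dev\phi_k$ is bounded, apply (B4). Otherwise $m_k$ tends to a constant $w'$ locally uniformly outside a point $w$.

If $w\in\mH$, the images exhaust $\mS^n\setminus\{w'\}$. All the balls meet a fixed small ball around $x$, so the inverses of $\dev$ glue and $\mS^n\setminus\{w'\}$ lifts. Then $\tM$ is $\R^n$ or $\mS^n$, which is excluded.

If $w\notin\mH$, then $w'=\dev x$. Outside a small neighborhood of $w$, the map $\phi_k$ is $m_k$ followed by a fixed local inverse of $\dev$. In that region there are no ideal points, and $\kappa\to0$ uniformly. But one of the two ends lies in that region.
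\end{proof}

In particular, $\kappa$ is bounded below on core geodesics, and a ball contains a uniform $g$-neighborhood of its core geodesics. For round balls $\{|x-c|>R\}$ and $\{|x-c'|>R'\}$, the number
$$\Theta=\frac{|c-c'|^2-(R-R')^2}{RR'}$$
is a M\"obius invariant of the pair.

\begin{lem}\label{lip}
Let $x,x'$ lie on core geodesics of $B,B'$. If $d=d_g(x,x')$ is small, then $\Theta(B,B')\le Cd^2$, with $C$ depending only on $M$. If $x=x'$, then $B=B'$.
\end{lem}

\begin{proof}
Choose coordinates with $x=\infty$ and $B=\{|y|>1\}$, such that the geodesic has ends $\pm e_n$. By Lemma~\ref{compact}, $B'=\{|y-c|>R\}$ with $c$ and $R$ bounded, and $1/|x'|\le Cd$. So the midpoint $m$ of the two ends of the geodesic through $x'$ satisfies $|m-c|\le Cd$. Applying (B1) to each pair of ends gives
$$R^2\ge1+|c|^2,\qquad |m|^2+R^2-|m-c|^2\le1.$$
Thus $|c|^2\le R^2-1\le C^2d^2$.
\end{proof}

Fix $x_0\in\tM$ and coordinates with $\dev x_0=\infty$. Let $\Xi=\Xi(x_0)\subset\R^n$ be the closure of the union of the sets $I(B)$ over all $B\ni x_0$. It is compact.

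\begin{lem}\label{far}
A round ball containing $\infty$ lifts to a ball $B\ni x_0$ if and only if it misses $\Xi$. In that case $I(B)=\Xi\cap\partial\dev B$.
\end{lem}

\begin{proof}
Necessity is (B1). If the round ball does not lift, then the largest concentric one that does has an ideal point, which proves sufficiency.

Let $\xi\in\Xi\cap\partial\dev B$ be a limit of points $\xi_k\in I(B_k)$ with $B_k\ni x_0$. If $\xi\notin I(B)$, a small round neighborhood of $\xi$ lifts to a ball $U$ meeting $B$. For large $k$ the images of $U$, $B$ and $B_k$ have a common point. So $U$ meets $B_k$, contrary to (B1).
\end{proof}

Thus the complement of $\conv\Xi$ lifts to $\tM$, and $\Xi$ has at least two points. For $c\in\R^n$ put
\begin{equation}\label{h}
h(c)=\max_{\xi\in\Xi}\big(|\xi|^2-2c\cdot\xi\big),\qquad R(c)^2=h(c)+|c|^2.
\end{equation}
Then $B_c=\{|x-c|>R(c)\}$ is a ball containing $x_0$, and $I_c=I(B_c)$ is the set of maximizers. The convex function $h$ has subdifferential $\partial h(c)=-2\conv I_c$.

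\subsection{Complex singularities of the Green function}

Lift the Green function $G$ of $D$ to $\tM\times\tM$, and express it in the Euclidean metric by conformal covariance. By \cite[Section~2]{AHM},
$$\omega_{n-1}G(x,y)=-\frac{x-y}{|x-y|^n}+v(x,y)$$
near the diagonal, where vectors act by Clifford multiplication. The remainder $v$ is smooth, and it is harmonic in each variable since $G(x,y)^*=G(y,x)$. Up to a positive conformal factor, $\alpha(x)=v(x,x)$. So $\alpha$ is real analytic in flat charts, and it vanishes identically if it vanishes on an open set.

In given coordinates, call $\beta\in\Gamma$ \emph{linear} if $\rho(\beta)x=e^{\ell_\beta}A_\beta x$ with $A_\beta\in SO(n)$. The spin structure determines a lift $u\in\mathrm{Spin}(n)$ of $A_\beta$. Put
\begin{align*}
Q_\beta(x)&=4\sinh^2(\ell_\beta/2)\,|x|^2+|A_\beta x-x|^2,\\
N_\beta(x)&=e^{-\ell_\beta/2}\,xu-e^{\ell_\beta/2}\,ux,\\
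\mu_\beta&=\max_{|x|=1}\|xu^{-1}-ux\|.
\end{align*}
With $T=xu^{-1}-ux$ we have $(N_\beta+N_{\beta^{-1}})(x)=e^{\ell_\beta/2}T-e^{-\ell_\beta/2}u^{-1}Tu$. Therefore
\begin{equation}\label{size}
2\mu_\beta\sinh\frac{|\ell_\beta|}2\le\|N_\beta+N_{\beta^{-1}}\|\le2\mu_\beta\cosh\frac{\ell_\beta}2.
\end{equation}
If $\mu_\beta=0$, then $u$ commutes with all products $xy$, so that $\Lambda^2A_\beta=1$. Since $n\ge3$,
\begin{equation}\label{mu}
\mu_\beta=0\ \Longrightarrow\ A_\beta=\pm1.
\end{equation}
By compactness, $A_\beta$ is close to $\pm1$ whenever $\mu_\beta$ is small.

Now fix a ball of the form
\begin{equation}\label{ball}
B=\{x\cdot\nu>b+b'|x|^2\},\qquad|\nu|=1,\quad b,b'\ge0.
\end{equation}
We call $\nu$ its \emph{normal}, and we put
$$\chi_\beta=\max_{|x|=1}Q_\beta(x)-Q_\beta(\nu)=\|A_\beta-1\|^2-|A_\beta\nu-\nu|^2\in[0,4].$$
A \emph{partner} of a linear element $\gamma$ is a linear element $\beta$ such that $\beta B$ meets $B$ and $Q_\beta=\eta_\beta Q_\gamma$ for some $\eta_\beta>0$. The next proposition is the only place where the vanishing of $\alpha$ is used.

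\begin{prop}\label{poles}
Assume $\alpha\equiv0$. Let $\gamma$ be linear with $\ell_\gamma>0$. Suppose that $\gamma B$ meets $B$ and that $\chi_\gamma>16\,bb'e^{\ell_\gamma}$. Then there is a finite set $\Delta=\Delta^{-1}$ of partners of $\gamma$, containing $\gamma$, such that
$$\sum_{\beta\in\Delta}\eta_\beta^{-n/2}N_\beta=0.$$
\end{prop}

\begin{proof}
Extend the Euclidean product complex bilinearly. For $z\in\mathbb C^n$ let
$$S_z=\{x\in\R^n:(x-z)^2=0\}.$$
This is a point or an $(n-2)$-sphere, with center $\operatorname{Re}z$ and radius $|\operatorname{Im}z|$.

\emph{A complex zero of $Q_\gamma$.} The top eigenspace of $Q_\gamma$ has dimension at least two, since $1\ne A_\gamma\in SO(n)$. Choose $e\perp\nu$ in it with $Q_\gamma(e)=Q_\gamma(\nu)$. Then $Q_\gamma(\nu+ie)=0$, and
$$t^2:=(\nu+ie)^2=\frac{\chi_\gamma}{\max_{|x|=1}Q_\gamma(x)}>4bb'.$$
Take $t>0$. After a dilation we may assume $b,b'<t/2$. For $z=(\nu+ie)/t$, the points of $S_z$ satisfy $x\cdot\nu=\frac t2(1+|x|^2)$. Hence $S_z\subset B$.

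Choose a Euclidean ball $E\Subset B$ that contains $S_z$ and meets $\gamma E$. The Lie ball $\widehat E=\{w\in\mathbb C^n:S_w\subset E\}$ is open and connected, and it contains $E$ and $z$.

\emph{The singular terms of $G$.} The set $F=\{\beta:\beta\overline E\cap\overline E\ne\emptyset\}$ is finite. For $\beta\in F$ write $m=\rho(\beta)$. Let $u(y)$ be the lift of $m'(y)/|m'(y)|$ to $\mathrm{Spin}(n)$ given by the spin structure, and put
$$N_\beta(x,y)=\frac{(x-my)\,u(y)}{|m'(y)|^{1/2}},\qquad Q_\beta(x,y)=\frac{|x-my|^2}{|m'(y)|}.$$
Both are polynomials (compare \cite{Ry}). This is clear if $m$ is affine. Otherwise
\begin{equation}\label{normal}
m(y)=p+r^2O\frac{y-q}{|y-q|^2},\qquad O\in O(n),
\end{equation}
and it follows from $|m'(y)|=r^2/|y-q|^2$ and $u(y)=\widetilde O\,(y-q)/|y-q|$, where $\widetilde O\in\mathrm{Pin}(n)$ lifts $O$. For linear $\beta$, their restrictions to the diagonal are $N_\beta(x)$ and $Q_\beta(x)$.

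By conformal covariance, $K_\beta=-N_\beta Q_\beta^{-n/2}$ is harmonic in each variable, and it is the singular part of $\omega_{n-1}G$ along $x=\beta y$. Since $\dev$ is injective on $B\cup\beta B$, it has no other singularity in $B\times B$. So
$$W=\omega_{n-1}G-\sum_{\beta\in F}K_\beta$$
is smooth and separately harmonic near $\overline E\times\overline E$. On $E$ we have
\begin{equation}\label{alpha}
0=\alpha(x)=W(x,x)-\sum_{\beta\in F\setminus\{1\}}\frac{N_\beta(x,x)}{Q_\beta(x,x)^{n/2}}.
\end{equation}

\emph{Continuation.} Apply Poisson's formula in both variables. Since $(w-\xi)^2\ne0$ for $w\in\widehat E$ and $\xi\in\partial E$, the function $W(x,x)$ continues holomorphically along every path in $\widehat E$.

The form $Q_\gamma$ has rank $n\ge3$, so it is irreducible. It is not proportional to $|x|^2$. Let $\Delta$ be the set of $\beta\in F\setminus\{1\}$ for which $Q_\gamma$ divides $Q_\beta(x,x)$. In the case \eqref{normal}, the leading term of $Q_\beta(x,x)$ is $|x|^4/r^2$. Hence every $\beta\in\Delta$ has affine holonomy, and $Q_\beta(x,x)=\eta_\beta Q_\gamma(x)$. In particular $\rho(\beta)$ fixes $0$, and $\eta_\beta>0$ by (B3). So $\Delta$ consists of the partners of $\gamma$ in $F$.

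Continue \eqref{alpha} along a path that avoids the zeros of the denominators and ends at a generic point of $\{Q_\gamma=0\}\cap\widehat E$. All terms outside $\Delta$ stay bounded. Thus the linear function $\sum_\Delta\eta_\beta^{-n/2}N_\beta$ vanishes on an open subset of the quadric, and so it is zero.
\end{proof}

\subsection{Examples}

The sphere and the flat tori with nontrivial spin structure have $\ker D=0$ and $\alpha\equiv0$ \cite{AHM}. Here are further examples.

\begin{example}[Fuchsian manifolds]\label{fuchs}
Let $C_0=\R e_1\cup\{\infty\}$. The group $PSL_2(\R)$ acts on $\mS^n$, preserving $C_0$ and commuting with $O(n-1)$. Let $\Gamma_0\subset PSL_2(\R)$ be infinite, torsion free and convex cocompact, with limit set $\Lambda$. A lift of $\Gamma_0$ to $SL_2(\R)$ defines a spin structure on the closed manifold $M_0=(\mS^n\setminus\Lambda)/\Gamma_0$.

Away from $C_0$, this manifold is conformal to the complete product $(\mH^2/\Gamma_0)\times\mS^{n-2}$, with the bounding spin structure on the second factor. On the product, $D^2\ge(n-2)^2/4$. The conformal change multiplies $|\psi|^2dv$ by $O(1/\operatorname{dist}(\cdot,C_0))$, which is integrable. So a harmonic spinor on $M_0$ gives an $L^2$ harmonic spinor on the product, and hence $\ker D=0$.

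The Dirac operator with coefficients in the real Clifford algebra is then invertible too, and it is odd. So $\alpha(x)$ is a real, odd, self-adjoint element of that algebra. It is therefore a sum of monomials of degree $3\bmod4$.

Let $w$ be a unit vector orthogonal to $e_1$ and $x$, and let $s_w$ be the reflection in $w^\perp$. The map $\psi\mapsto w\cdot\psi\circ s_w$ commutes with $SL_2(\R)$ and anticommutes with $D$. Hence $\alpha(x)$ anticommutes with every such $w$. It therefore involves only directions in the span of $e_1$ and $x$, and so $\alpha(x)=0$.
\end{example}

\section{The estimates on rotation parts}

In Sections 3 and 4 we assume $\alpha\equiv0$.

\subsection{Returns}

A M\"obius transformation is \emph{loxodromic} if it is conjugate to $x\mapsto e^\ell Ax$ with $\ell>0$. We call $\ell$ its length and $A$ its rotation part. Let $s_v$ denote the reflection in $v^\perp$. The derivative of \eqref{normal} at $y$ has orthogonal part $Os_{y-q}$.

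Write $m_k\to(p,q,O)$ if $r_k\to0$ and $(p_k,q_k,O_k)\to(p,q,O)$ in \eqref{normal}. This is unaffected by composition with maps tending to the identity. If $p\ne q$, then $m_k$ is eventually loxodromic, its length tends to infinity, and its attracting and repelling fixed points tend to $p$ and $q$. Differentiating at the attracting fixed point, we see that
\begin{equation}\label{rot}
\text{the rotation part of $m_k$ tends to }1\iff O=s_{p-q}.
\end{equation}

\begin{defn}
Let $p\ne q$ be ideal points of a ball $B$. A \emph{return to $B$ along $(p,q)$} is a sequence of balls $B_k$ and elements $\gamma_k\in\Gamma$ with the following properties:
\begin{itemize}
\item $B_k\to B$ and $\gamma_k^{-1}B_k\to B$;
\item $\rho(\gamma_k)$ is loxodromic, its length tends to infinity, and its attracting and repelling fixed points tend to $p$ and $q$.
\end{itemize}
If a return exists, the pair $(p,q)$ is \emph{recurrent}. The return is \emph{twisted} if the rotation parts stay away from $1$.
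\end{defn}

Given a return, choose a convergent sequence of coordinates in which $\gamma=\gamma_k$ is linear, $\rho(\gamma)=e^\ell A$. By (B3), $B_k$ has the form \eqref{ball}. The convergence of $B_k$ and of $\gamma^{-1}B_k$ gives
\begin{equation}\label{ret}
b\to0,\qquad b'e^\ell\to0,\qquad|A\nu-\nu|\to0.
\end{equation}
Partners and the numbers $\chi_\beta$ always refer to $B_k$. For a twisted return, $\chi_\gamma$ is bounded below.

\begin{lem}\label{four}
Suppose that the limit set of a discrete M\"obius group is not contained in a circle. Then the group contains loxodromic elements $f_1,f_2$ with four distinct fixed points, and there are integers $i_k,j_k\to\infty$ with $j_k/i_k\to\infty$, such that the rotation parts of $f_1^{i_k}$ and $f_2^{j_k}$ tend to $1$ while that of $f_1^{i_k}f_2^{j_k}$ stays away from $1$.
\end{lem}

\begin{proof}
Pairs of loxodromic fixed points are dense in the square of the limit set. So we can choose $f_1,f_2$ whose attracting points $p_1,p_2$ and repelling points $q_1,q_2$ do not lie on one circle. We take these points to be finite. By compactness of $SO(n)$, we can choose the exponents so that the rotation parts of the powers tend to $1$. By \eqref{rot} and the chain rule,
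$$f_1^{i_k}f_2^{j_k}\to(p_1,\ q_2,\ s_{p_1-q_1}s_{p_2-q_1}s_{p_2-q_2}).$$
If its rotation part tended to $1$, we would have $s_{p_1-q_1}s_{p_2-q_1}=s_{p_1-q_2}s_{p_2-q_2}$. By the inscribed angle theorem, the four points would then lie on a circle.
\end{proof}

\subsection{The case of a complete pencil}

\begin{prop}\label{circ}
If $\tM$ contains a complete pencil, then $M$ is circular.
\end{prop}

\begin{proof}
We use Lemma~\ref{complete}. If $\tM=\mS^n\setminus\Lambda$, then $\Gamma$ acts discretely on $X=\mH^{n+1}$. Its limit set is $\Lambda$, because $M$ is compact and $\tM$ is dense.

If $\tM=\mH^{n-1}\times\R$, put $X=\mH^{n-1}$ and $\Lambda=S$. Then $\Gamma$ is a cocompact lattice of isometries of the product, and the projection of such a lattice to the isometry group of $X$ is discrete \cite[Chapter~VIII]{Ra}. The subgroup acting trivially on $\R$ is normal with virtually abelian quotient, so its limit set is $\Lambda$.

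Suppose that $\Lambda$ lies on no circle. Take $f_1,f_2$ as in Lemma~\ref{four}, acting trivially on $\R$ in the second case. Let $B$ be a ball of the pencil. Its boundary contains the four fixed points. Hence $B_k=f_1^{i_k}B$ and $\gamma=f_1^{i_k}f_2^{j_k}$ form a twisted return.

The axes of $\gamma$ in $X$ converge to the geodesic from $q_2$ to $p_1$. They differ from it, since two loxodromic elements of a discrete group cannot share exactly one fixed point.

We claim that, for large $k$, every linear $\beta$ has $\ell_\beta\in\ell\Z$. Otherwise there is one with $0<\ell_\beta\le\ell/2$. The axes of $f_2^{j_k}\gamma f_2^{-j_k}=f_2^{j_k}f_1^{i_k}$ also converge. So the axis of $\gamma$ stays at bounded distance from the axis $L$ of $f_2$ along a segment of length $(1-o(1))\ell$. Then $L$ and $\beta L$ are at bounded distance along segments whose lengths tend to infinity. Since $L$ projects to a closed geodesic, discreteness forces $\beta L=L$. Then $L$ is the axis of $\gamma$, which is false.

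Let $\beta$ be a partner of $\gamma$ with $\ell_\beta\ge0$. The factor $\eta_\beta=\chi_\beta/\chi_\gamma$ is bounded, so $\ell_\beta\le\ell+C$. Thus $\ell_\beta$ is $0$ or $\ell$. Put $\tau=\beta$ or $\tau=\gamma^{-1}\beta$ accordingly. Then $\tau$ fixes the axis of $\gamma$ pointwise, so we may assume that its action on $X$ is independent of $k$. Since the axes vary, $\rho(\tau)$ fixes a vector $w\ne0$.

If $\ell_\beta=0$, this gives $Q_\beta(w)=0$, which is impossible. If $\ell_\beta=\ell$, it gives $\eta_\beta=1$. Then $|A_\beta\nu-\nu|\to0$ and $\beta^{-1}B_k\to B$. By (B4), we may assume that $\tau$ is constant. It preserves $B$ and fixes a point of $B$, so $\tau=1$.

Thus $\gamma^{\pm1}$ are the only partners. Proposition~\ref{poles}, \eqref{size} and \eqref{mu} give $A=\pm1$. This is impossible for a twisted return.
\end{proof}

\emph{Until the end of Section 4, we assume that $\tM$ contains no complete pencil.} We shall reach a contradiction.

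\subsection{Periodic half-spaces}

\begin{lem}\label{periodic}
Let $\gamma\ne1$ be linear. Suppose that $B$ and $\gamma B$ are joined by a finite chain of balls of the form $\{x\cdot\nu>0\}$, each meeting the next. Then $\ell_\gamma\ne0$ and $A_\gamma=1$.
\end{lem}

\begin{proof}
Let $\mathcal N$ be the set of balls joined to $B$ by such chains, and let $\Gamma'$ be the group of linear elements preserving $\mathcal N$. We first find a member of $\mathcal N$ fixed by $\Gamma'$. If all normals lie in a plane, then $\mathcal N$ is a pencil of finite length, and we take its midpoint.

Otherwise some member meets two others such that the three normals are independent. By (B2), $\dev$ is injective on their union. Add further members one at a time, each meeting the union of the previous ones. The images overlap in a half-space minus a convex cone that contains no $(n-2)$-dimensional subspace. This set is connected, so $\dev$ remains injective.

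It follows that the normals of the members of $\mathcal N$ are exactly the unit vectors of a convex cone. This cone is not a subspace, since there is no complete pencil. Averaging a relative interior point over the closure of $\{A_\beta:\beta\in\Gamma'\}$ gives a fixed normal, and hence a fixed member.

Let $\nu$ be the normal of the fixed member. The group $\Gamma'$ acts freely and properly on the ray $\R_+\nu$ in this ball. So it is generated by one element $\beta$ with $\ell_\beta>0$. Suppose that $A_\beta\ne1$. With respect to the fixed ball, the partners of $\beta$ lie in $\Gamma'$. The ratio
$$\frac{\chi_{\beta^m}}{Q_{\beta^m}(\nu)}=\frac{\|A_\beta^m-1\|^2}{4\sinh^2(m\ell_\beta/2)}$$
is strictly smaller for $|m|\ge2$ than for $m=1$. So $\beta^{\pm1}$ are the only partners. Proposition~\ref{poles}, \eqref{size} and \eqref{mu} give $A_\beta=-1$, contrary to $A_\beta\nu=\nu$.
\end{proof}

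\begin{lem}\label{half}
If $n\ge4$, there is no pencil of length $\pi$.
\end{lem}

\begin{proof}
Let $(B_t)_{|t|\le\pi/2}$ be one. The images of $B_\pm=B_{\pm\pi/2}$ are the two sides of a hypersphere $\Pi$. Let $W$ be the component of $\dev^{-1}\Pi$ that intersects $B_0$. By connectedness, $B_+$ and $B_-$ lie on the two sides of $W$ at each of its points. So $\dev$ is injective on $V=B_+\cup W\cup B_-$, and $V$ contains every ball that intersects $W$. The boundary $\partial W$ of $\dev W$ in $\Pi$ consists of ideal points of both $B_+$ and $B_-$. We show that the translates of $W$ can be assumed uniformly separated.

\emph{Case 1: $\partial W$ lies in no $(n-2)$-sphere.} Suppose that $\gamma W\ne W$ intersects $V$. Then it intersects one of $B_\pm$, say $B_+$. Both balls $\gamma B_\pm$ meet $B_+$, so $\partial W\subset\Pi\cap\rho(\gamma)\Pi$ by (B1). This is a contradiction. As $V$ contains a uniform neighborhood of $W$, the translates are uniformly separated.

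\emph{Case 2: $\partial W$ lies in an $(n-2)$-sphere $S\subset\Pi$.} The set $\mS^n\setminus S$ does not lift. So $W$ is a disc bounded by $S$, and $V$ contains a pencil of length $\pi$ with axis $S$. Replace $(B_t)$ by the maximal extension of this pencil, with its midpoint at $t=0$, and redefine $W$ accordingly.

By (B1), $I(B_t)=S$ for $|t|<\pi/2$. Let $W_t\subset B_t$ be the hyperbolic hyperplane spanned by $S$. These hyperplanes fill $B_0$, which contains a uniform neighborhood of $W=W_0$. If $\gamma W$ intersects $W_t$, then $\gamma B_0=B_t$ by Lemma~\ref{lip}. So $\gamma$ preserves the maximal pencil and its midpoint, and $\gamma W=W$.

In both cases the stabilizer of $W$ acts cocompactly on $W$. So does its subgroup $\Gamma'$ preserving $B_+$. This is a discrete group of isometries of $B_+$, and by cocompactness its limit set contains $\partial W$. By Lemma~\ref{periodic}, its loxodromic elements have trivial rotation part. By Lemma~\ref{four}, $\partial W$ lies in a circle. For $n\ge4$ this is impossible in either case.
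\end{proof}

\subsection{The main estimate}

\begin{prop}\label{notwist}
There is no twisted return.
\end{prop}

\begin{proof}
Suppose that there is one. Use the notation of \eqref{ret}, and let $\chi_\gamma\ge3c>0$. Call a sequence of balls \eqref{ball} \emph{flat at scale $r$} if $b/r+b'r\to0$. For linear $\beta$, the ball $\beta B_k$ has normal $A_\beta\nu$. It is flat at all scales $e^t$ with $t$ at bounded distance from $[\ell_\beta,\ell_\beta+\ell]$. We also have
\begin{equation}\label{opp}
|A_\beta\nu+\nu|^2\ge\chi_\beta.
\end{equation}

Among the linear $\beta$ such that $\beta B_k$ meets $B_k$ and $0\le\ell_\beta\le\ell$, let $\gamma_*$ maximize
\begin{equation}\label{max}
\chi_\beta-c\Big(\frac{\ell_\beta}\ell+\frac{\ell_\beta}{1+\ell_\beta}\Big).
\end{equation}
Only elements with $\chi_\beta\ge c$ compete, and there are finitely many of them by \eqref{opp} and (B4). Put $\ell_*=\ell_{\gamma_*}$. Let $\mathcal P$ be the set of partners $\beta$ of $\gamma_*$ with $\ell_\beta\ge0$. They satisfy $\eta_\beta\le\chi_\beta/c$, and hence $\ell_\beta\le\ell+C$. Moreover,
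\begin{equation}\label{osc}
|A_\beta x-x|^2\text{ oscillates by at most }4\eta_\beta\text{ on the unit sphere.}
\end{equation}

\emph{Step 1: $|A_\beta\nu+\nu|$ is bounded below on $\mathcal P$.}
Suppose that $\varsigma=|A_\beta\nu+\nu|\to0$. Then $\eta_\beta\to0$ by \eqref{opp}, and $A_\beta\to-1$ by \eqref{osc}. So $n$ is even. Evaluating the two forms at $\nu$ gives $\eta_\beta\ge e^{\ell_\beta-\ell}/4$. Hence $\ell_\beta\le\ell$ and $\varsigma^2\ge c\,e^{\ell_\beta-\ell}/4$.

The union $B_k\cup\beta B_k$ contains the ball
$$B'=\big\{x\cdot(\nu+A_\beta\nu)>b(1+e^{\ell_\beta})+b'(1+e^{-\ell_\beta})|x|^2\big\}.$$
By \eqref{ret} and the bound on $\varsigma$, the three balls $B_k$, $B'$, $\beta B_k$ are flat at scale $r=e^{(\ell+\ell_\beta)/2}$. The point $r\nu$ lies on the geodesic of $B_k$ between $\nu$ and $e^\ell\nu$, and $\kappa$ is bounded below at these two points. Apply Lemma~\ref{compact} at $r\nu$. The three balls converge to half-spaces with normals $\nu$, $w$, $-\nu$, where $w\perp\nu$, and each meets the next. This contradicts Lemma~\ref{half}.

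\emph{Step 2: $|\ell_\beta-\ell_{\beta'}|\to\infty$ uniformly for distinct $\beta,\beta'\in\mathcal P\cup\{1\}$.}
Suppose that the difference is bounded, and put $\tau=\beta^{-1}\beta'$. The balls $B_k$, $\beta^{-1}B_k$, $\tau B_k$ are flat at scale $1$, and each meets the next. By Step~1 and (B4), they converge to a chain of half-spaces, and we may assume that $\tau\ne1$ is constant.

By Lemma~\ref{periodic}, $\rho(\tau)$ is loxodromic. Its two fixed points are those of $\rho(\gamma_k)$, so all $\gamma_k$ are linear in the limiting coordinates. By (B2) and \eqref{ret}, $\gamma_kB$ meets $B$. Lemma~\ref{periodic} now gives $A=1$, a contradiction.

\emph{Step 3: the shortest partner.}
By Step~2, $\ell_*\to\infty$. By \eqref{ret}, Proposition~\ref{poles} applies to $\gamma_*$. For $\beta\in\mathcal P$ we have $\eta_\beta=(1+o(1))e^{\ell_\beta-\ell_*}$. From now on, let $\beta$ be the element of $\Delta\cap\mathcal P$ with the smallest $\ell_\beta$. By \eqref{size} and Step~2,
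$$\mu_\beta\le C\sum_{\beta'\in\Delta\cap\mathcal P,\ \beta'\ne\beta}e^{-(n-1)(\ell_{\beta'}-\ell_\beta)/2}\longrightarrow0.$$
By \eqref{mu} and Step~1, $\theta:=\|A_\beta-1\|\to0$. Hence $\eta_\beta\to0$ and $d:=\ell_*-\ell_\beta\to\infty$.

The balls $B_k$, $\beta^{-1}B_k$, $\gamma_*^{-1}B_k$ are flat at scale $1$, and their images have a common point. By (B2), $\gamma_*\beta^{-1}$ competes in \eqref{max}. Since $\chi_{\gamma_*\beta^{-1}}\ge\chi_{\gamma_*}-8\theta$, maximality gives
\begin{equation}\label{theta}
8\theta\ge c\Big(\frac{\ell_\beta}\ell+\frac1{(d+2)^2}\Big).
\end{equation}
In particular $\eta_\beta=O(e^{-d})=o(\theta^2)$. By \eqref{osc}, $(A_\beta-1)/\theta$ tends to an orthogonal matrix $J$. It is also skew, so $J^2=-1$.

\emph{Step 4: construction of a complete pencil.}
Put $t=\min(c/8,1)$, $j=\lfloor t/\theta\rfloor$ and $\tau=\beta^j$. Then $A_\tau\to e^{tJ}$, and $\ell_\tau\le\ell$ by \eqref{theta}. The balls $\beta^{-i}B_k$ with $0\le i\le j$ are flat at scale $1$. Each meets the next, and all their images contain $\nu$. So $\tau B_k$ meets $B_k$.

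Let $m$ range over a fixed finite interval of integers containing $0$. The balls $\gamma^mB_k$ define a continuous lift of the ray $\R_+\nu$ over the scales at which they are flat. So do the balls $\tau\gamma^mB_k$, because $t<\pi/2$. The two lifts agree at one point, and hence on their common range. Thus $\gamma^mB_k$ meets $\tau\gamma^{m'}B_k$ whenever the intervals $[m\ell,(m+1)\ell]$ and $\ell_\tau+[m'\ell,(m'+1)\ell]$ intersect.

For $i\in\Z$ choose $m_i$ with $-i\ell_\tau\in[m_i\ell,(m_i+1)\ell]$ and $m_0=0$. Then $|m_i|\le|i|+1$. The balls $\tau^i\gamma^{m_i}B_k$ are flat at scale $1$, and each meets the next for large $k$. They converge to half-spaces with normals $(e^{tJ})^i\nu$, each meeting the next. These lie in a complete pencil, a contradiction.
\end{proof}

\section{The ideal points of round balls}

We keep the assumptions that $\alpha\equiv0$ and that there is no complete pencil.

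\subsection{Recurrent pairs}

Call $\zeta\in I(B)$ \emph{periodic} if it is fixed by a loxodromic element of the stabilizer of $B$. There are at most countably many periodic points.

\begin{lem}\label{parallel}
Suppose that $B$ has at least two ideal points and that $\zeta\in I(B)$ is not periodic. Choose coordinates with $\zeta=\infty$. Then there is a unit vector $v$ such that $p-q\in\R v$ for every recurrent pair of finite points $p,q\in I(B)$.
\end{lem}

\begin{proof}
Write $\delta_tx=e^tx$ and $T_vx=x+v$. We may assume that $B$ has a frame $\phi$ with $\dev\phi=\mathrm{id}$, and that $0\in I(B)$. By Lemma~\ref{compact}, the frames $\phi\delta_t$ are precompact modulo $\Gamma$. So for each small $\ep>0$ there is an $L$, and there are sequences $s\to\infty$, $t\in[s+1,s+L]$ and $\gamma\in\Gamma$, such that $\gamma B$ meets $B$ and
$$m=\delta_{-s}\,\rho(\gamma)\,\delta_t$$
is $\ep$-close to the identity. Write $m=T_{m(0)}m_0$. For $u\ge0$ the map $\delta_um_0\delta_{-u}$ is $C\ep$-close to the identity, and it tends to a linear map as $u\to\infty$. Put $w=\rho(\gamma)(0)=e^sm(0)$.

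Suppose that $w$ is bounded. Then $\rho(\gamma)=T_w(\delta_sm_0\delta_{-s})\delta_{s-t}$ converges to a similarity $x\mapsto\lambda Ax+w$, with $\lambda<1$ and $A$ close to $1$. By (B4) we may assume that $\gamma$ is constant. Choose $\tau_s\in\Gamma$ such that $\tau_s\phi\delta_s$ converges. By (B4), we may assume that $\tau_s\gamma\tau_s^{-1}$ is constant too. In the coordinates of the limit frame its holonomy is $\lambda A$, and it moves the limit ball to a ball meeting it. So $A=1$ by Lemma~\ref{periodic}. Then $B$ and $\gamma B$ are parallel half-spaces, and they are equal by (B1). Thus $\zeta$ is periodic, contrary to the hypothesis.

Hence $|w|\to\infty$. Subtract $u=-\log|m(0)|$ from both $s$ and $t$. The new value $s=\log|w|$ still tends to infinity, and the new $m$ is $C\ep$-close to $T_{w/|w|}$. Let $\ep\to0$ and take a diagonal sequence. We obtain $s_j,t_j\to\infty$, elements $\tau_j,\tau_j'\in\Gamma$ and a unit vector $v$ with
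$$\tau_j\phi\delta_{s_j}\to\psi,\qquad\tau_j'\phi\delta_{t_j}\to\psi',\qquad\dev\psi'=\dev\psi\circ T_v.$$
The two limit balls meet, and $0$ is ideal for both frames. By (B1) they are the same ball $B'$. In the coordinates of $\psi$, both $0$ and $v$ belong to $I(B')$.

Now let $(B_k,\gamma_k)$ be a return to $B$ along $(p,q)$. By Proposition~\ref{notwist} and \eqref{rot}, $\rho(\gamma_k)\to(p,q,s_{p-q})$. If $k=k(j)$ grows fast enough, then
$$\delta_{-s_j}\,\rho(\gamma_k)\,\delta_{t_j}T_{-v}\to(0,v,s_{p-q}),$$
and $(\tau_jB_k,\ \tau_j\gamma_k(\tau_j')^{-1})$ is a return to $B'$ along $(0,v)$. Its holonomy is the displayed map, up to factors tending to the identity. Proposition~\ref{notwist} gives $s_{p-q}=s_v$.
\end{proof}

Call $p,q\in I(B)$ an \emph{edge} if, in coordinates where $\partial\dev B$ is the unit sphere, the segment $[p,q]$ is a one-dimensional face of $\conv I(B)$. Faces need not be exposed. The notion is independent of the coordinates, since M\"obius transformations of a sphere are projective.

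\begin{lem}\label{edge}
Every edge is recurrent.
\end{lem}

\begin{proof}
Take $x_0$ on the geodesic of the edge. We may assume that $B=\{|x|>1\}$ and that the edge is $\pm e_n$. With $h$ as in \eqref{h}, put
$$H(y)=\min_{t\in\R}h(y,t),\qquad y\in\R^{n-1},$$
and let $c=c(y)=(y,t)$ be a minimizer. Since $h(y,t)\ge1+2|t|$ and $H(y)\le1+2|y|$, we have $|t|\le|y|$. The function $H$ is convex, and
$$-\tfrac12\partial H(y)=\conv I_c\cap\{x_n=0\}.$$

The origin is an extreme point of $\partial H(0)$. So it is a limit of gradients $\nabla H(y)$ with $y\to0$ \cite[Theorem~25.6]{Ro}. Hence, for small $\ep>0$, the open set on which $|y|<\ep$ and $\partial H(y)$ lies in the open $\ep$-ball is nonempty. Choose in it a compact set $E$ of positive measure, at whose points $H$ is differentiable.

For $y\in E$, the set $\conv I_c$ intersects $\{x_n=0\}$ in a single point. This point is close to $0$, so it is not a vertex. Therefore $\conv I_c$ is a segment crossing the hyperplane, and the minimizer $c(y)$ is unique and continuous on $E$. As $\ep\to0$, these segments converge uniformly to $[-e_n,e_n]$, the only chord of $I(B)$ through $0$. Let $x_y(t)$ be the unique core geodesic of $B_c$. Parametrize it by hyperbolic arclength from the point nearest to $x_0$, and direct it towards the end near $e_n$.

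On $E$, the function $H$ is $\ep$-Lipschitz. So $|R(c)-R(c')|\le C\ep|c-c'|$ for $c=c(y)$ and $c'=c(y')$, and hence $\Theta(B_c,B_{c'})\ge\frac12|y-y'|^2$. By Lemma~\ref{lip}, the geodesics are disjoint, and the map $x_y(t)\mapsto y$ is Lipschitz on their union $Y$. Its fibers have infinite $g$-length, since $\kappa$ is bounded below. By the coarea inequality \cite[2.10.25]{F}, $Y$ has infinite volume.

Since $M$ has finite volume, there are $\Gamma$-orbits containing arbitrarily many points of $Y$. If $\gamma x_{y'}(t')=x_y(t)$, then $\gamma B_{c'}=B_c$ by Lemma~\ref{lip}, and $\gamma$ maps one geodesic onto the other. At least half of the points in such an orbit have matching directions. So there are infinitely many $\gamma$ for which
$$\gamma x_{y'}(\,\cdot\,)=x_y(\,\cdot+T)$$
with some $y,y'\in E$ and $T\in\R$. By properness, $T$ is unbounded. Replacing $\gamma$ by its inverse if necessary, we can choose $T>1/\ep$. As $\ep\to0$, the pairs $(B_c,\gamma)$ form a return along $(e_n,-e_n)$.
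\end{proof}

\subsection{Ideal sets lie on circles}

\begin{lem}\label{nocircle}
No set $I(B)$ intersects a rectifiable curve in a set of positive length.
\end{lem}

\begin{proof}
Suppose that one does. Rescale at a density point where the curve has a tangent, following a core geodesic that ends there. Lemma~\ref{compact} and (B4) produce a ball whose ideal set contains a circle.

Let $C_0$ and $PSL_2(\R)$ be as in Example~\ref{fuchs}. Modulo $\Gamma$, the frames for which all of $C_0$ is ideal form a nonempty compact set. The group $PSL_2(\R)$ acts on it on the right. Let $Z$ be a minimal closed invariant subset.

Let $R_t$ be the rotation by $t$ in the $(x_{n-1},x_n)$-plane. It commutes with $PSL_2(\R)$. Each $\phi\in Z$ determines a maximal pencil with images $\dev\phi(R_t\mH)$, for $t$ in an interval $J(\phi)$. The condition $t\in J(\phi)$ is closed and invariant, so $J(\phi)$ is constant on $Z$. It is not $\R$. Rotating all frames to an endpoint gives another minimal set. We may thus assume that $0$ is an endpoint of $J(\phi)$, say the upper one.

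We claim that some frame in $Z$ has an ideal point outside $C_0$. Let $\phi\in Z$, with $\dev\phi=\mathrm{id}$. For small $t>0$, the half-space $R_t\mH$ has no lift through $\phi(o)$. Among its hyperbolic balls centered at $o$, the largest one that lifts has an ideal point $\zeta_t\in R_t\mH\setminus\mH$.

Use translations and dilations in $PSL_2(\R)$ to make $\zeta_t$ a unit vector orthogonal to $e_1$, and let $t\to0$. The frames converge in $Z$, and $\zeta_t$ tends to a unit vector $\zeta\perp e_1,e_n$. The auxiliary balls have diameter at least $1-o(1)$, since they intersect the span of $e_1$ and $e_n$. So they converge to a ball contained in that of the limit frame. By (B4), $\zeta$ is ideal, which proves the claim.

Call the limit frame $\phi$ again, and its ball $B$. We may assume that $\zeta$ is not periodic. Indeed, a loxodromic element of the stabilizer that fixes $\zeta$ moves $C_0$ to a different circle in $I(B)$, and that circle contains nonperiodic points outside $C_0$.

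By minimality, the return times of $\phi$ to any neighborhood of $\phi$ are syndetic. So for each $p\in C_0$ there are $m_k\in PSL_2(\R)$ with $\phi m_k\to\phi$ modulo $\Gamma$ and $m_ko\to p$. Let $q(p)=\lim m_k^{-1}o$. Fix one point $p_0$, with its sequence $m_k^0$, and put $q_0=q(p_0)$.

Let $p\notin\{p_0,q_0\}$. If $q(p)=p_0$, then $(p,p_0)$ is recurrent. Otherwise the products $m_km_j^0$ with $k\gg j$ show that $(p,q_0)$ is recurrent. Send $\zeta$ to $\infty$, so that $C_0$ becomes a bounded circle. Infinitely many chords issuing from one of its points are recurrent. This contradicts Lemma~\ref{parallel}.
\end{proof}

\begin{prop}\label{planar}
For every ball $B$, the set $I(B)$ is a null subset of a circle.
\end{prop}

\begin{proof}
By Lemma~\ref{nocircle}, it suffices to show that $I(B)$ lies in a circle. Suppose that it does not. If all its points were periodic, it would be countable, and the stabilizer of $B$ would be a nonelementary discrete group. But the uncountable limit set of this group lies in $I(B)$. So there is a nonperiodic point, which we send to $\infty$.

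Put $P=I(B)\setminus\{\infty\}\subset\R^{n-1}$, and let $v$ be given by Lemma~\ref{parallel}. For $c\in\R^{n-1}$, let $P_c$ be the set of points of $P$ nearest to $c$. It is the vertex set of a face of the convex hull of $I(B)$ in the unit sphere model. So the edges of $\conv P_c$ are edges of $B$. By Lemmas~\ref{edge} and \ref{parallel}, they are parallel to $v$.

Suppose that $\conv P_c$ has dimension at least two. Among its faces of dimension at least two, take one of least dimension, $F$. Its relative boundary consists of vertices and of edges parallel to $v$. If $v$ is parallel to $F$, each line in direction $v$ through the relative interior leaves $F$ at vertices. Otherwise all boundary points are vertices. In both cases $P_c$ contains a circular arc, contrary to Lemma~\ref{nocircle}.

Let $\pi$ be the projection onto $v^\perp$. We have shown that $\pi(P_c)$ is a single point, which therefore depends continuously on $c$. It is not constant, since $P$ is not collinear.

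The set $\conv P_c$ is the subdifferential of the convex function $\max_{p\in P}(c\cdot p-|p|^2/2)$, whose gradient is locally of bounded variation. Restricting to a generic segment, we find a map $f$ of bounded variation, with values in $P$, such that $\pi f$ is continuous and not constant. The image of $f$ lies on a rectifiable curve and has positive length. This contradicts Lemma~\ref{nocircle}.
\end{proof}

\subsection{The balls through a point}

\begin{prop}\label{local}
For every $x_0\in\tM$, the set $\Xi(x_0)$ is contained in the ideal set of one ball. In particular, it lies in a circle.
\end{prop}

\begin{proof}
We use the notation of \eqref{h}. The set $\Xi'=\bigcup_cI_c$ is dense in $\Xi$.

\emph{Step 1: $\Xi'$ is a countable union of sets of upper box dimension less than $1$.}
Fix $c$ and $\xi\in I_c$. Let $\Xi_\delta$ be the set of points $\xi'$ such that $\xi'\in I_{c'}$ and $|c'-c|+|\xi'-\xi|\le\delta$ for some $c'$. Consider the Hausdorff limits of the sets
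$$r_k^{-1}(\Xi_{\delta_k}-\xi_k)\cap\{|x|\le1\},\qquad\delta_k,r_k\to0,\quad\xi_k\in\Xi_{\delta_k}.$$

Let $c_k$ be a center belonging to $\xi_k$. Apply Lemma~\ref{compact} in $B_{c_k}$, at distance $r_k$ from $\xi_k$ on the ray from $x_0$ to $\xi_k$. The limit is a half-space $B'$. The translates of $x_0$ leave every compact set, so $\infty\in I(B')$. The balls belonging to other points of $\Xi_{\delta_k}$ within distance $r_k$ of $\xi_k$ converge to parallel half-spaces. These equal $B'$ by (B1). So the limit set lies in $I(B')$. By Proposition~\ref{planar}, it is a null subset of a line.

These limit sets form a compact family. Each is covered by finitely many open Euclidean balls whose diameters add up to at most $1/2$, and finitely many such covers serve for the whole family. Hence there are $s<1$ and $\delta,r_0,\ep_0>0$ with the following property. For $r\le r_0$, the part of $\Xi_\delta$ in a ball of radius $r$ centered on $\Xi_\delta$ is covered by balls centered on $\Xi_\delta$, with radii $r_i\in[\ep_0r,r/2]$ and $\sum r_i^s\le r^s$.

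Iterate until the radii fall below $\ep$. This covers $\Xi_\delta$ by $O(\ep^{-s})$ balls of radius $\ep$. Countably many of the sets $\Xi_\delta$ cover $\Xi'$.

\emph{Step 2: $\Xi$ lies in an affine plane.}
Otherwise there is an orthogonal projection $\pi$ onto a subspace $\R^3$ such that $\pi(\conv\Xi)$ has interior points. For each interior point $y$, the function $h(c)+2c\cdot y$ attains its minimum over $c\in\R^3$. So these points are covered by the cells
$$F_c=\pi(\conv I_c)=\Big\{y:\ h(c)+2c\cdot y=\min_{c'\in\R^3}\big(h(c')+2c'\cdot y\big)\Big\},\qquad c\in\R^3.$$
By Proposition~\ref{planar}, the cells have dimension at most two. By Step~1, $\pi\Xi'$ has length zero, and the segments joining its points cover a null set. So a set of positive volume is covered by the open nondegenerate triangles whose vertices lie in a common set $\pi I_c$.

If such a triangle intersects a cell $F_{c'}$, then it lies in that cell, by the displayed description. Hence two triangles are coplanar or disjoint. We show that the triangles close to a given one, $T_0$, cover a null set. Since countably many such neighborhoods contain all triangles, this is a contradiction.

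Place $T_0$ in $\R^2\times\{0\}$ with barycenter $0$. Nearby triangles lie in graphs of affine functions $a$, and two distinct such functions differ at every point of $\frac12T_0$. So $a=a_s$ is determined by $s=a(0)$, and it is Lipschitz in $s$. Let $\mathcal S$ be the set of values of $s$. It suffices to show that $\mathcal S$ is null.

Extend $s\mapsto a_s$ to a Lipschitz map on $\R$ with $a_s(0)=s$. At almost every $s\in\mathcal S$ it has a derivative $\dot a_s$, and $\dot a_s(0)=1$. So a triangle in the graph of $a_s$ has a vertex $\xi_s=(y_s,a_s(y_s))\in\pi\Xi'$ with $\dot a_s(y_s)\ge1$. Let $\mathcal S_m$ be the set of those $s$ for which
$$|a_{s'}(y_s)-a_s(y_s)|\ge\tfrac12|s'-s|\qquad\text{whenever }|s'-s|<1/m.$$
The sets $\mathcal S_m$ cover almost all of $\mathcal S$. For $s,s'\in\mathcal S_m$ with $|s-s'|<1/m$,
$$\tfrac12|s-s'|\le|a_{s'}(y_s)-a_{s'}(y_{s'})|+|a_{s'}(y_{s'})-a_s(y_s)|\le C|\xi_s-\xi_{s'}|.$$
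So $\mathcal S_m$ is locally a Lipschitz image of a subset of $\pi\Xi'$. Hence it is null.

\emph{Step 3.}
Take a half-space whose boundary contains the plane of Step~2. It misses $\conv\Xi$, so it lifts to a ball $B$ that meets every $B_c$. By (B1), $I_c\subset I(B)$ for all $c$. Therefore $\Xi\subset I(B)$.
\end{proof}

\section{Proofs of Theorems~\ref{main1} and \ref{main2}}

Assume that $\alpha$ vanishes on a nonempty open set. By analyticity, $\alpha\equiv0$. Suppose that $\tM$ contains no complete pencil, so that Section~4 applies.

The set $\Xi(x_0)$ has at least three points. Otherwise the complement of a line would lift to $\tM$, and this would give a complete pencil. By Proposition~\ref{local}, some ball $B$ has three ideal points. Let $C$ be the circle through them, and take a maximal pencil through $B$ whose axis contains $C$.

This pencil is not complete, so it has an end ball $B'$. By (B1), the three points are ideal for $B'$. For $x_1\in B'$, Proposition~\ref{local} now gives $\Xi(x_1)\subset C$. Small rotations of $\dev B'$ about the axis contain $\dev x_1$ and miss $C$, so they lift by Lemma~\ref{far}. This contradicts the maximality of the pencil.

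Thus $\tM$ contains a complete pencil, and $M$ is circular by Proposition~\ref{circ}.

For the converse, let $M$ be circular with $\Lambda\subset C_0$. If $\Lambda$ has at most one point, take the sphere or a flat torus with a nontrivial spin structure. If $\Lambda$ has two points or equals $C_0$, apply Example~\ref{fuchs} to a cyclic group or to a closed surface group.

In the remaining case, $\Gamma$ preserves $C_0$, so it is a discrete subgroup of $\operatorname{Isom}(\mH^2)\times O(n-1)$. The second factor is compact. Hence the projection of $\Gamma$ to the first factor is discrete, and it still acts properly and cocompactly on $\mS^n\setminus\Lambda$. By Selberg's lemma it has a torsion free subgroup $\Gamma_0\subset PSL_2(\R)$ of finite index, and Example~\ref{fuchs} applies. This completes the proof of Theorem~\ref{main1}.

Finally, if $M$ is not circular, then $\alpha\not\equiv0$ by Theorem~\ref{main1}. Theorem~\ref{old} gives the strict inequalities, and Ammann's theorem \cite{A2}, quoted in the introduction, gives the minimizers. Theorem~\ref{main2} follows. \qed

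\end{document}
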